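\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bA{\mathbb{A}}
\newcommand\bC{\mathbb{C}}
\newcommand\bF{\mathbb{F}}
\newcommand\bG{\mathbb{G}}
\newcommand\bP{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\fX{\mathfrak{X}}
\newcommand\Mbar{\overline{\mathcal{M}}}
\newcommand\HH{\mathrm{H}}
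\newcommand\ten{\otimes}
\newcommand\onto{\twoheadrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title{Rigidity of the period map in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In \cite{Farb}, Farb classified the holomorphic maps from the moduli space $\cM_g$ of curves to the moduli space $\cA_h$ of principally polarised abelian varieties, for $g\ge 3$ and $h\le g$. The only non-constant one is the period map $j:\cM_g\to\cA_g$. This paper treats the same problem over an algebraically closed field $k$ of any characteristic $p>0$. The closest earlier result is due to Cheng (\cite{Cheng} Theorem 1.17), who proves that $j$ is infinitesimally rigid over $k$, and suggests looking for characteristic $p$ forms of Farb's rigidity questions.

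Two new phenomena have to be allowed for. We can compose $j$ with the Frobenius endomorphism $\Phi$ of $\cM_g$, and an abelian variety can move in a family without changing its isogeny class. Theorem \ref{main} shows that nothing else happens: if $g\ge 3$, $h\le g$, and the image of $f:\cM_g\to\cA_h$ is not contained in one isogeny class, then $h=g$ and
$$
f\cong j\circ\Phi^r
$$
for a unique $r\ge 0$. Over $\bC$, the condition on the image just says that $f$ is non-constant. Over $k$ it is stronger, and Example \ref{genus3} shows that it is needed. Non-constancy does suffice if the image meets the ordinary locus, or if $f$ factors through $\cM_h$. In particular, every non-constant endomorphism of $\cM_g$ is a power of Frobenius (Theorem \ref{curves}). The maps with image inside one isogeny class are not classified here, and, unlike \cite{Farb}, we do not consider marked points.

Farb's argument begins with the classification of low-dimensional representations of the mapping class group $\Mod_g$ (\cite{FH}, \cite{Korkmaz}), and we use the same starting point. The difficulty in characteristic $p$ is that $\Mod_g$ only controls the covers of $\cM_g$ which are tamely ramified at infinity. Most of the paper is devoted to showing that there are no others.

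Section \ref{cones} deals with the cone over a projective curve. Computing the degree of a discriminant in two ways shows that a cover of the punctured cone cannot be wildly ramified on the rulings.

In Section \ref{pi1}, each arc transverse to the boundary of $\Mbar_g$ is realised as a ruling of such a cone. The cone is obtained by moving the node around the curve, the obstructions being killed by finite, possibly inseparable, base change. It follows that for $g\ge 3$ there is a surjection (Corollary \ref{special})
$$
\widehat{\Mod}_g\onto\pi_1(\cM_{g})
$$
onto the whole \'etale fundamental group over $k$.

Section \ref{rigidity} combines this with the isogeny theorem of Zarhin and Mori, and with a description of the isogeny class of the generic Jacobian, to prove the rigidity statements.

\section{Ramification on cones}\label{cones}

Fix an algebraically closed field $k$ of characteristic $p>0$, and a finite group $G$. The letter $T$ will denote a smooth projective connected curve over $k$. A \emph{cover} of $T$ is a finite surjective $k$-morphism from another such curve, and need not be separable. The Frobenius covers $T^{(1/p^m)}\to T$ multiply the degrees of line bundles by $p^m$, while leaving the genus unchanged.

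\subsection{Tame torsors}

\begin{definition}
A $G$-torsor over a discretely valued field of residue characteristic $p$ is \emph{tame} if the image of inertia in $G$ has order prime to $p$. Let $X$ be a regular scheme or Deligne--Mumford stack over $k$, and $D\subset X$ a divisor of normal crossings. A $G$-torsor on $X-D$ is \emph{tame along} a component of $D$ if it is tame for the valuation defined by that component (on an \'etale chart, if $X$ is a stack).
\end{definition}

We will use Abhyankar's lemma (\cite{SGA1} XIII \S5) in the following form. If the torsor is tame along all components of $D$ through a point $x$, then it is tame after pulling back to any discrete valuation ring whose closed point maps to $x$ and whose generic point maps to $X-D$.

\begin{lemma}\label{constants}
Let $F$ be a field, with algebraic closure $\bar F$.
\begin{enumerate}
\item Given a finite \'etale $F((t))$-algebra $\Lambda$, there is a finite extension $F'/F$ for which $\Lambda\ten_{F((t))}F'((t))$ is a product of fields with residue field $F'$.
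\item If $F$ is separably closed, then $F((t))\to\bar F((t))$ induces an isomorphism of absolute Galois groups.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_\infty$ be the union of the fields $F'((t))$, for $F'\subset\bar F$ finite over $F$. This is a Henselian discretely valued field, with residue field $\bar F$ and completion $\bar F((t))$. Each finite separable extension of $F_\infty$ is therefore defined by an Eisenstein polynomial, whose coefficients lie in some $F'((t))$. This gives the first part. For the second, $F_\infty$ is purely inseparable over $F((t))$, and has the same absolute Galois group as its completion.
\end{proof}

\subsection{The discriminant inequality}

\begin{definition}\label{conedef}
Given a line bundle $L$ of positive degree on $T$, let $R=\bigoplus_{n\ge 0}\HH^0(T,L^n)$, and let $\hat R$ be its completion at the irrelevant ideal. Set
$$
V=\Spec_T\Big(\bigoplus_{n\ge0}L^n\Big),\qquad S(T,L)=V\times_{\Spec R}\Spec\hat R.
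$$
Write $\rho:S(T,L)\to T$ for the projection, and $E\cong T$ for the zero section. For a closed point $b\in T$, the fibre $\rho^{-1}(b)\cong\Spec k[[t]]$ is the \emph{ruling} over $b$.
\end{definition}

The scheme $S=S(T,L)$ is regular of dimension two. It is projective over $\hat R$, with closed fibre supported on $E$, and it has the same formal completion along $E$ as $V$ does. We have $\cO_S(-E)|_E=L$, and the completed local ring at the generic point of $E$ is $k(T)[[t]]$. For a cover $T'\to T$, we have $S(T',L|_{T'})=S\times_TT'$.

\begin{theorem}\label{cone}
Let $S=S(T,L)$, and let $\Sigma\subset T$ be a finite set of closed points. Let $Y$ be a $G$-torsor on $S-(E\cup\rho^{-1}\Sigma)$ which is tame along $\rho^{-1}\Sigma$. Then for every closed point $b\in T-\Sigma$, the restriction of $Y$ to the generic point of $\rho^{-1}(b)$ is tame.
\end{theorem}
\begin{proof}
We are free to replace $T$ by a cover and $b$ by a point above it, since this preserves the hypotheses and does not change the ruling.

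First take a cover whose ramification indices over $\Sigma$ are divisible by the prime-to-$p$ part of $|G|$. The torsor then becomes unramified along $\rho^{-1}\Sigma$, so it extends over the one-dimensional regular scheme $S-E$. Let $\pi:\tilde S\to S$ be the normalisation of $S$ in $Y$, and let $E_1,\ldots,E_m$ be the irreducible components of $\pi^{-1}(E)$. By Lemma \ref{constants}, after a further cover we may assume that $k(E_i)=k(E)$ for all $i$. The $E_i$ have a common ramification index $e$, and $|G|=me$. We will show that $p\nmid e$.

The sheaf $\cB=\pi_*\cO_{\tilde S}$ is reflexive on a regular surface, so is locally free. Its trace form is non-degenerate away from $E$. Writing $d$ for the order of vanishing of the discriminant along $E$, we have $(\det\cB)^{\ten2}\cong\cO_S(-dE)$, and hence
\begin{equation}\label{disc}
\deg(\cB|_E)=\frac d2\deg L.
\end{equation}

We now bound this degree from above. For $0\le n\le e$, let $\cB^n\subset\cB$ consist of the functions vanishing to order at least $n$ along every $E_i$. As $\tilde S$ is normal, $\cB^e=\cB(-E)$. For $n<e$, the quotient $\cB^n/\cB^{n+1}$ is a coherent sheaf on $E$ which embeds in its generic fibre
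$$
\bigoplus_{i=1}^m\mathfrak m_i^n/\mathfrak m_i^{n+1},
$$
where $\mathfrak m_i$ is the maximal ideal at the generic point of $E_i$. Each summand is one-dimensional over $k(E)$, so the image of $\cB^n/\cB^{n+1}$ in the $i$th summand is a line bundle $L_{i,n}$ on $E$, and
$$
\deg(\cB^n/\cB^{n+1})\le\sum_i\deg L_{i,n}.
$$

Take a local equation $t$ for $E$, and local sections $\beta_1,\ldots,\beta_e$ of $\cB^n$. The function $\beta_1\cdots\beta_e/t^n$ has no pole along any $E_i$, so is regular on $\tilde S$. Its restriction to $E_i$ is an element of $k(E)$ integral over $\cO_E$, so lies in $\cO_E$. The formula
$$
\beta_1\ten\cdots\ten\beta_e\mapsto(\beta_1\cdots\beta_e/t^n)|_{E_i}\cdot t^n
$$
thus defines a non-zero map $L_{i,n}^{\ten e}\to L^{n}$, giving $\deg L_{i,n}\le\frac ne\deg L$. Summing over $i$ and $n$,
\begin{equation}\label{upper}
\deg(\cB|_E)\le m\sum_{n=0}^{e-1}\frac ne\deg L=\frac{m(e-1)}2\deg L.
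\end{equation}

Since $\deg L>0$, (\ref{disc}) and (\ref{upper}) give $d\le m(e-1)$. On the other hand, the residue extensions are trivial, so $d$ is the sum of the exponents of the different at the $E_i$. Each of these is at least $e-1$, with equality only when $p\nmid e$ (\cite{SerreLF} III Proposition 13). Therefore $p\nmid e$, and $Y$ is tame along $E$. Abhyankar's lemma at the point $b\in E$ completes the proof.
\end{proof}

\subsection{Sections of affine bundles}

\begin{definition}
A vector bundle on $T$ is \emph{non-negative} if it has a filtration by subbundles in which each quotient is a line bundle, either trivial or of positive degree.
\end{definition}

This property is preserved by extensions and by pulling back to covers. The next lemma is a pointed version of the familiar fact that coherent cohomology in characteristic $p$ can be killed by finite covers.

\begin{lemma}\label{section}
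Let $P\to T$ be a torsor under a non-negative vector bundle $\cV$, and take $q\in P(k)$, lying over $b\in T$. Then there are a cover $T'\to T$, a point $b'\in T'$ over $b$, and a $T$-morphism $T'\to P$ sending $b'$ to $q$.
\end{lemma}
\begin{proof}
Suppose that $\cV$ is a line bundle of positive degree. After a Frobenius cover we have $\HH^1(T,\cV(-b))=0$, where $b$ now denotes the reduced point above the original one. Then $P$ is trivial, and its sections take every value at $b$.

Suppose next that $\cV=\cO_T$. The group $\HH^1(T,\cO_T)$ is the sum of a subspace on which Frobenius is nilpotent and a subspace spanned by the image of $\HH^1_{\mathrm{\acute et}}(T,\bF_p)$ (\cite{SerreTop}). The first is killed by a Frobenius cover, and the second by an \'etale cover. Thus $P$ acquires a section, which we can adjust by a constant so that it passes through $q$.

In general, let $\cV_1\subset\cV$ be the first step of the filtration. By induction on the rank, we may assume that $P/\cV_1$ has a section through the image of $q$. The inverse image of this section in $P$ is a $\cV_1$-torsor containing $q$, to which one of the two cases above applies.
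\end{proof}

\section{The fundamental group of $\cM_g$}\label{pi1}

From now on, $g\ge3$. We write $\cM_g\subset\Mbar_g$ for the moduli stacks of smooth and of stable curves over $k$. Recall from \cite{DM} that $\Mbar_g$ is smooth and proper, and that its boundary is a divisor of normal crossings, whose branches at a point correspond to the nodes of the curve.

Fix a $G$-torsor $Y$ on $\cM_g$. We wish to show that $Y$ is tame along the boundary.

\subsection{Transverse arcs}

\begin{definition}
A \emph{transverse arc} is a $k$-morphism $\gamma:\Spec k[[t]]\to\Mbar_g$ under which the boundary divisor pulls back to $(t)$. Its \emph{centre} is the image of the closed point, a curve with exactly one node. We say that $Y$ is \emph{tame on} $\gamma$ if the torsor $\gamma^*Y$ over $k((t))$ is tame.
\end{definition}

\begin{lemma}\label{arcs}
Let $\Delta$ be a component of the boundary. Assume that for every algebraically closed field $k'\supset k$, the torsor $Y_{k'}$ is tame on all transverse arcs over $k'$ with centre in $\Delta$. Then $Y$ is tame along $\Delta$.
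\end{lemma}
\begin{proof}
As $k$ is perfect, the completed strict Henselisation of $\Mbar_g$ at the generic point of $\Delta$ is $k$-isomorphic to $F[[t]]$, for a separably closed field $F\supset k$. Taking $k'=\bar F$, the inclusion $F[[t]]\subset k'[[t]]$ defines a transverse arc over $k'$. By Lemma \ref{constants}, the absolute Galois groups of $F((t))$ and $k'((t))$ have the same image in $G$.
\end{proof}

\begin{theorem}\label{criterion}
Let $\fX\subset\Mbar_g$ be an open substack containing $\cM_g$, whose boundary is the union of two smooth divisors $\Delta$, $\Delta'$ meeting transversely, with $\Delta'$ possibly empty. Assume that $Y$ is tame along $\Delta'$. Given a morphism $u:T\to\Delta$, write
$$
L=u^*\cO_{\fX}(-\Delta),\qquad\Theta=u^*\cT_{\fX}(-\log(\Delta+\Delta')).
$$
If $\deg L>0$ and $\Theta\ten L$ is non-negative, then $Y$ is tame on every transverse arc $\gamma$ whose centre is a point $u(b)\notin\Delta'$.
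\end{theorem}
\begin{proof}
We will extend $u$, after passing to a cover, to a morphism $S(T,L)\to\fX$ which restricts to $\gamma$ on the ruling over $b$.

Recall that $[\bA^1/\bG_m]$ classifies line bundles equipped with a section. The divisors $\Delta$ and $\Delta'$ therefore define a morphism
$$
\phi:\fX\to[\bA^1/\bG_m]^2.
$$
This is smooth and relatively Deligne--Mumford, with relative tangent bundle $\cT_{\fX}(-\log(\Delta+\Delta'))$ (see \cite{OlssonLog}).

Let $\Sigma=u^*\Delta'$, which is an effective divisor on $T$ because $u(b)\notin\Delta'$. With $V$ as in Definition \ref{conedef}, the divisors $E$ and $\rho^*\Sigma$ define $\psi:V\to[\bA^1/\bG_m]^2$. Since $\cO_V(E)|_E=u^*\cO_{\fX}(\Delta)$, there is a canonical isomorphism $\phi\circ u\cong\psi|_E$. In other words, $u$ is a lift of $\psi$ over $E$.

Let $E^{(n)}\subset V$ be the $n$th infinitesimal neighbourhood of $E$, so $E^{(0)}=E$, and the ideal of $E^{(n-1)}$ in $E^{(n)}$ is $L^n$. By smoothness of $\phi$, the local extensions to $E^{(n)}$ of a given lift over $E^{(n-1)}$ form a torsor $P_n$ on $T$ under $\Theta\ten L^n$. This torsor is compatible with passage to covers, and its fibre at $b$ is the set of extensions on the ruling over $b$.

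Because $\gamma$ is transverse, $\phi\circ\gamma$ is isomorphic to the restriction of $\psi$ to this ruling. On rescaling the parameter of $\gamma$ by an element of $k^\times$, we may assume that the isomorphism agrees at the closed point with the canonical one. Thus $\gamma$ is a lift of $\psi$ over the ruling, compatible with $u$.

In particular, $\gamma$ gives a point of $P_1$ over $b$. By Lemma \ref{section}, after replacing $T$ by a cover, we obtain a lift over $E^{(1)}$ agreeing with $\gamma$. Now take a Frobenius cover, so that $\deg L\ge2g(T)$. For every $n\ge2$, the bundle $\Theta\ten L^n$ is then a successive extension of line bundles of degree at least $2g(T)$, and so
$$
\HH^1(T,\Theta\ten L^n(-b))=0.
$$
Hence each $P_n$ in turn has a section with the value at $b$ prescribed by $\gamma$, and no further covers are needed.

We have now constructed a formal family of stable curves over the completion of $S=S(T,L)$ along $E$. Since $S$ is projective over $\hat R$, and the dualising sheaf is relatively ample, Grothendieck's existence theorem gives a morphism $U:S\to\Mbar_g$. Every non-empty closed subset of $S$ meets $E$, so $U$ factors through $\fX$. Closed subschemes of $S$ are determined by their formal completions, so
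$$
U^*\Delta=E,\qquad U^*\Delta'=\rho^*\Sigma,
$$
and the restriction of $U$ to $\rho^{-1}(b)$ is $\gamma$.

Therefore $U^*Y$ is a torsor on $S-(E\cup\rho^{-1}\Sigma)$. It is tame along $\rho^{-1}\Sigma$ by Abhyankar's lemma, and Theorem \ref{cone} shows that it is tame on the ruling over $b$.
\end{proof}

\subsection{Separating nodes}

We will use the standard description of the boundary by clutching morphisms (\cite{Knudsen}). Such a morphism is \'etale onto the corresponding branch of the boundary, and the conormal bundle of the branch is the tensor product of the cotangent lines at the two points being glued. Note also that in the setting of Theorem \ref{criterion} there is an exact sequence
\begin{equation}\label{logseq}
0\to\cO_T\to\Theta\to u^*\cT_\Delta(-\log(\Delta\cap\Delta'))\to0.
\end{equation}

\begin{lemma}\label{sep}
The torsor $Y$ is tame along the boundary components $\Delta_i$, for $1\le i\le g/2$.
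\end{lemma}
\begin{proof}
Let $\fX$ consist of the smooth curves, together with the curves having a single node, which is separating. Let $\Delta$ be the boundary of $\fX$, and $\Delta'=\emptyset$.

A point of $\Delta$ is obtained by gluing smooth pointed curves $(C,b)$ and $(C',b')$. Since $g\ge3$, we may assume that $C$ has genus $a\ge2$. Take $T=C$, and define $u$ by letting the point of attachment vary over $C$, with $(C',b')$ fixed. Then $L\cong\omega_C$, which has positive degree.

The curve $C$ is a fibre of the smooth morphism $\cM_{a,1}\times\cM_{g-a,1}\to\cM_a\times\cM_{g-a,1}$, so there is an exact sequence
$$
0\to\omega_C^{-1}\to u^*\cT_\Delta\to\cO_C^{\,3g-5}\to0.
$$
By (\ref{logseq}), $\Theta\ten L$ is a successive extension of copies of $\omega_C$ and one copy of $\cO_C$, so is non-negative. Theorem \ref{criterion} now shows that $Y$ is tame on every transverse arc with centre in $\Delta$. The same holds over any algebraically closed extension of $k$, so we may apply Lemma \ref{arcs}.
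\end{proof}

\subsection{Non-separating nodes}

\begin{theorem}\label{tame}
For $g\ge3$, every finite \'etale cover of $\cM_g$ is tamely ramified along the boundary of $\Mbar_g$.
\end{theorem}
\begin{proof}
It is enough to consider a torsor $Y$, and by Lemma \ref{sep} only the component $\Delta_0$ remains. Let $\fX$ consist of the curves with at most one non-separating node and at most one separating node. Let $\Delta$ (resp.\ $\Delta'$) be the locus where there is a non-separating (resp.\ separating) node. These divisors are smooth and meet transversely, and $Y$ is tame along $\Delta'$.

A point of $\Delta-\Delta'$ is obtained by gluing distinct points $x,b$ of a smooth curve $C$ of genus $g-1$. Let $T=C$ be the fibre of $\Mbar_{g-1,2}\to\Mbar_{g-1,1}$ over $(C,x)$, and let $u$ be the clutching morphism. The curve $u(x)$ consists of $C$ with a nodal rational curve attached at $x$. Thus $u$ maps $C$ into $\Delta$, and $u^*\Delta'=x$.

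The cotangent lines at the fixed and moving points restrict on $C$ to $\cO_C(x)$ and $\omega_C(x)$ respectively. Hence $L\cong\omega_C(2x)$, of degree $2g-2$. Over $\cM_{g-1,1}$, the stack $\Mbar_{g-1,2}$ is the smooth universal curve, and $\Delta'$ pulls back to its tautological section. This gives an exact sequence
$$
0\to\omega_C(x)^{-1}\to u^*\cT_\Delta(-\log(\Delta\cap\Delta'))\to\cO_C^{\,3g-5}\to0.
$$
By (\ref{logseq}), $\Theta\ten L$ is a successive extension of copies of $L$ and one copy of $\cO_C(x)$, so is non-negative. The result follows from Theorem \ref{criterion} and Lemma \ref{arcs}, as before.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item The theorem fails for $g=2$. The coarse moduli space is then affine, so has infinitely many Artin--Schreier covers, whereas the tame fundamental group is topologically finitely generated.
\item The hypothesis of Theorem \ref{criterion} may be compared with Saito's characteristic form (\cite{Saito}), which measures wild ramification by a differential form with a pole of order greater than one. Non-negativity of $\Theta\ten L$ leaves no room for such a form along $T$. The proof above does not use that theory.
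\end{enumerate}
\end{remarks}

\subsection{Consequences for local systems}

Let $\Mod_g$ be the mapping class group of a closed surface of genus $g$, and let $l\ne p$ be a prime. By the \emph{standard} representation of $\pi_1(\cM_g)$, we mean the $l$-adic Tate module of the universal Jacobian.

\begin{corollary}\label{special}
There is a surjection $\widehat{\Mod}_g\onto\pi_1(\cM_g)$ which, for every $l\ne p$, pulls back the standard representation to the usual action of $\Mod_g$ on the first homology of the surface with coefficients in $\Z_l$.
\end{corollary}
\begin{proof}
By Theorem \ref{tame}, $\pi_1(\cM_g)$ equals the tame fundamental group, so this is Grothendieck's specialisation theorem (\cite{SGA1} XIII, \cite{GM}). We recall why the argument applies to the stack $\Mbar_g$.

Let $W$ be the ring of Witt vectors of $k$. Over $W$, the stack of stable curves is smooth and proper, and its boundary is a relative divisor of normal crossings. Given a connected tame cover of $\cM_g$, the normalisation of $\Mbar_g$ in it is \'etale locally a union of generalised Kummer covers. Such covers lift uniquely modulo each power of $p$, and the resulting formal cover is algebraic by the existence theorem for proper stacks (\cite{OlssonProper} Theorem 1.4). The lift is proper and flat over $W$, with geometrically normal fibres. Its geometric generic fibre is therefore connected (\cite{DM} Theorem 4.17), hence irreducible.

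Lifting thus takes connected covers to connected covers, and so defines a surjection from the geometric fundamental group in characteristic zero, which is $\widehat{\Mod}_g$ (\cite{Oda}). Finally, the $l^n$-torsion of the universal Jacobian over $W$ is a tame cover, so is the lift of its special fibre.
\end{proof}

\begin{corollary}\label{lowrank}
A continuous representation of $\pi_1(\cM_g)$ on a $\Q_l$-vector space of dimension at most $2g$ is either trivial, or isomorphic to the standard representation tensored with $\Q_l$.
\end{corollary}
\begin{proof}
For $g\ge3$, every homomorphism $\Mod_g\to\GL_n(\bC)$ with $n<2g$ is trivial (\cite{FH}, \cite{Korkmaz}), and every non-trivial one with $n=2g$ is conjugate to the action on homology (\cite{Korkmaz}). Choose a field embedding $\Q_l\to\bC$. Representations which become isomorphic over $\bC$ are already isomorphic over $\Q_l$, so the statement holds after restriction to $\Mod_g$. By Corollary \ref{special}, this group has dense image in $\pi_1(\cM_g)$.
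\end{proof}

\section{Rigidity}\label{rigidity}

Since $g\ge3$, the generic curve has no non-trivial automorphisms, so $\cM_g$ is generically a scheme. Let $K$ be its function field, $C/K$ the generic curve, and $J$ the Jacobian of $C$. The absolute Galois group $\Gal_K$ surjects onto $\pi_1(\cM_g)$.

Let $\cA_h$ be the moduli stack of principally polarised abelian varieties of dimension $h$ over $k$, and $j:\cM_g\to\cA_g$ the period map. Let $\Phi$ be the endomorphism of $\cM_g$ which pulls a family back along the absolute Frobenius of its base. Thus the generic fibre of $j\circ\Phi^r$ is $J^{(p^r)}$. All morphisms of stacks are over $k$, and a morphism is called \emph{constant} if it is constant on coarse moduli spaces.

\subsection{Abelian schemes up to isogeny}

\begin{theorem}\label{isogeny}
Let $A$ be an abelian scheme over $\cM_g$, of relative dimension $h\le g$. Then one of the following holds:
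\begin{enumerate}
\item $A$ is isogenous to $A_0\times\cM_g$, for an abelian variety $A_0$ over $k$;
\item $h=g$, and $A_K$ is isogenous to $J$ over $K$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Corollary \ref{lowrank} to the rational Tate module $V_lA$.

Suppose that it is trivial, so that all the $l$-power torsion of $A_K$ is $K$-rational. Let $\tau:(A_0)_K\to A_K$ be the $K/k$-trace. This has finite kernel, and the Lang--N\'eron theorem says that $A(K)/\tau A_0(k)$ is finitely generated (see \cite{Conrad}). The divisible group $A(K)[l^\infty]$ is therefore contained in $\tau A_0(k)$. Since it is Zariski dense, $\tau$ is an isogeny. Homomorphisms of abelian schemes over a normal base extend uniquely from the generic point (\cite{FC} Proposition I.2.7), giving the first case.

Otherwise, $h=g$ and $V_lA\cong V_lJ$ as representations of $\Gal_K$. Choose a finitely generated field $k_0\subset k$ over which $A$ is defined, and let $K_0$ be the function field of the moduli stack over $k_0$. As $V_lJ$ is absolutely irreducible, $\Hom_{\Gal_K}(V_lJ,V_lA)$ is a line. The group $\Gal_{K_0}$ acts on it through a character $\chi$ of $\Gal_{k_0}$, and
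$$
V_lA\cong V_lJ\ten\chi
$$
as representations of $\Gal_{K_0}$. Both Tate modules have determinant $\Q_l(g)$, so $\chi^{2g}=1$. After a finite extension of $k_0$, we may assume that $\chi$ is trivial. By the theorem of Zarhin and Mori (see \cite{MBpinceaux}, \cite{Zarhin}), abelian varieties over a finitely generated field of characteristic $p$ are isogenous when their rational $l$-adic Tate modules are isomorphic. This gives the second case.
\end{proof}

\subsection{The isogeny class of the generic Jacobian}

\begin{lemma}\label{facts}
The Jacobian $J$ has the following properties:
\begin{enumerate}
\item $\End_K(J)=\Z$;
\item $J$ is ordinary, and $\Gal_K$ acts irreducibly on $J[q](\bar K)$ for every prime $q$, including $q=p$;
\item $J$ is not isomorphic to $B^{(p)}$ for any abelian variety $B$ over $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part holds because $V_lJ$ is absolutely irreducible. For $q\ne p$, the image of $\Gal_K$ on $J[q]$ is $\Sp_{2g}(\bF_q)$, by Corollary \ref{special}. The generic curve is ordinary, and the image of $\Gal_K$ on $J[p](\bar K)$ is $\GL_g(\bF_p)$, by a theorem of Ekedahl (\cite{Ekedahl}; see also \cite{AP}). This proves the second part.

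Derivations of $K$ kill $p$th powers, so the Kodaira--Spencer map of $B^{(p)}$ is zero. That of $J$ is the map
$$
\mathrm{Der}_k(K)\cong\HH^1(C,\cT_C)\to\HH^1(J,\cT_J)
$$
dual to the multiplication $\HH^0(C,\omega_C)^{\ten2}\to\HH^0(C,\omega_C^{2})$ (\cite{OS}), which is non-zero.
\end{proof}

\begin{lemma}\label{class}
Any abelian variety $A$ over $K$ which is $K$-isogenous to $J$ is isomorphic to $J^{(p^r)}$ for a unique $r\ge0$, and has only one principal polarisation.
\end{lemma}
\begin{proof}
The group $\Hom_K(J,A)$ is infinite cyclic. Let $v$ be a generator, with kernel $H$. Then $H$ does not contain $J[q]$ for any prime $q$. By irreducibility, $H[q]=0$ for all $q\ne p$, so the order of $H$ is a power of $p$.

Write $F$ for the relative Frobenius. Since $J$ is ordinary, the connected part of $J[p^\infty]$ is of multiplicative type. Its finite subgroup schemes correspond to the Galois-stable lattices in its character group, which is the $p$-adic Tate module of $J$. This module is irreducible modulo $p$, so its only stable sublattices are its multiples by powers of $p$. Hence the identity component of $H$ is $\ker F^r$ for some $r\ge0$, and $v$ factorises as
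$$
J\xrightarrow{F^r}J^{(p^r)}\to A,
$$
where the second map has \'etale kernel $H'$.

Assume that $H'\ne0$. By irreducibility, $H'[p]$ contains every geometric $p$-torsion point of $J^{(p^r)}$, so is \'etale of order $p^g$. If $r\ge1$, then it has the same points as the kernel of the Verschiebung $J^{(p^r)}\to J^{(p^{r-1})}$. Both subgroups are \'etale, so they coincide. It follows that $v$ factors through $pF^{r-1}$, which contradicts the choice of $v$. If $r=0$, then $J[p]=\ker F\times H'[p]$. Setting $B=J/H'[p]$, we obtain $B^{(p)}\cong J/J[p]\cong J$, contrary to Lemma \ref{facts}. Therefore $H'=0$, and $A\cong J^{(p^r)}$.

The integer $r$ is unique because, for each $s$, the isogeny $F^s$ generates $\Hom_K(J,J^{(p^s)})$ and has degree $p^{sg}$. Finally, $\End_K(A)=\Z$, so there are just two isomorphisms from $A$ to its dual. These differ by a sign, so only one is a polarisation.
\end{proof}

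\subsection{Morphisms to $\cA_h$}

\begin{theorem}\label{main}
Let $k$ be algebraically closed of characteristic $p>0$, let $g\ge3$, and let $h\le g$. If the image of $f:\cM_g\to\cA_h$ is not contained in a single isogeny class, then $h=g$, and
$$
f\cong j\circ\Phi^r
$$
for a unique $r\ge0$.
\end{theorem}
\begin{proof}
Let $A$ be the abelian scheme classified by $f$. The hypothesis excludes the first case of Theorem \ref{isogeny}. Thus $h=g$, and Lemma \ref{class} shows that $f$ and $j\circ\Phi^r$ are isomorphic over $K$, for a unique $r$. The space of isomorphisms between two polarised abelian schemes is finite over the base. Since $\cM_g$ is normal, the isomorphism over $K$ extends to $\cM_g$.
\end{proof}

\begin{corollary}
Let $h\le g$, and let $f:\cM_g\to\cA_h$ be a non-constant morphism whose image meets the ordinary locus. Then $h=g$, and $f\cong j\circ\Phi^r$ for some $r\ge0$.
\end{corollary}
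\begin{proof}
We must exclude the first case of Theorem \ref{isogeny}. In that case $A_0$ would be ordinary, so every finite subgroup scheme of $(A_0)_{\bar K}$ would be defined over $k$. Then $A_{\bar K}$ would be defined over $k$, as would each of its polarisations, making $f$ constant.
\end{proof}

\begin{example}\label{genus3}
The hypothesis of Theorem \ref{main} cannot be weakened to non-constancy in general. Over $\bC$, Igusa's Siegel modular forms $\chi_{18}$ and $\Sigma_{140}$ of degree three vanish simultaneously only at products, while $\chi_{18}$ vanishes at a Jacobian precisely when the curve is hyperelliptic (\cite{Igusa}). Hence
$$
(\chi_{18}^{70}:\Sigma_{140}^{9}):\cM_3\to\bP^1
$$
is a non-constant morphism. By spreading out, there is such a morphism in characteristic $p$ for all large $p$. Composing it with Moret-Bailly's non-constant family of principally polarised supersingular abelian surfaces over $\bP^1$ (\cite{MBfamilles}) gives a non-constant morphism $\cM_3\to\cA_2$. Thus Farb's theorem, read literally, is false in these characteristics, even after allowing for Frobenius twists.
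\end{example}

\subsection{Morphisms to $\cM_h$}

For families of curves, the exception in Theorem \ref{main} does not arise. The following is a characteristic $p$ counterpart of results of Royden (\cite{Royden}) and of Antonakoudis, Aramayona and Souto (\cite{AAS}).

\begin{theorem}\label{curves}
Let $g\ge3$ and $2\le h\le g$. If $f:\cM_g\to\cM_h$ is non-constant, then $h=g$, and $f\cong\Phi^r$ for a unique $r\ge0$. In particular, every automorphism of $\cM_g$ over $k$ is isomorphic to the identity.
\end{theorem}
\begin{proof}
Let $D\to\cM_g$ be the family classified by $f$, and apply Theorem \ref{isogeny} to its Jacobian.

In the second case, Lemma \ref{class} and Torelli's theorem show that $D_K$ and $C^{(p^r)}$ are isomorphic over $\bar K$, for a unique $r$. The scheme of isomorphisms between them is unramified over $K$, with a single geometric point, so the isomorphism is defined over $K$. It extends to $\cM_g$ as in Theorem \ref{main}.

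It remains to show that $f$ is constant in the first case. For $l\ne p$, let $\Pi$ be the pro-$l$ fundamental group of a geometric fibre of $D$. The outer action $\pi_1(\cM_g)\to\Out(\Pi)$ is trivial on the abelianisation of $\Pi$, so its image is a pro-$l$ group. As $\Mod_g$ is perfect for $g\ge3$ (\cite{Powell}), Corollary \ref{special} shows that this image is trivial.

By Stix's criterion (\cite{Stix}), a smooth proper curve of genus at least two over a dense open subset of a normal variety extends to a smooth curve over the whole variety, provided that its outer pro-$l$ monodromy representations extend. We apply this on \'etale charts of $\Mbar_g$. The extensions are unique, so glue to give
$$
\bar f:\Mbar_g\to\cM_h.
$$

Let $N$ be the pull-back under $\bar f$ of an ample line bundle on the coarse space of $\cM_h$. Every smooth proper family of curves of genus $h$ over $\bP^1$ is isotrivial (\cite{Szpiro}), so $N$ has degree zero on every morphism $\bP^1\to\Mbar_g$. By \cite{Moriwaki}, $\Pic(\Mbar_g)\ten\Q$ is spanned by the Hodge class and the boundary classes, so we may write
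$$
N=a\lambda-\sum_{0\le i\le g/2}b_i\delta_i.
$$

Now consider the following families over $\bP^1$, as in \cite{GKM} \S2. Gluing the universal curve over $\Mbar_{0,4}$ to a fixed $4$-pointed curve of genus $g-3$ gives degree $b_0$. Gluing it to a fixed $1$-pointed curve of genus $i$ and a fixed $3$-pointed curve of genus $g-i-2$ gives degree $b_i$, for $1\le i\le g/2$. Attaching a general pencil of plane cubics to a fixed curve of genus $g-1$ gives degree $a-12b_0+b_1$. All of these degrees vanish, so $N$ is torsion. Since $\Mbar_g$ is proper and connected, $\bar f$ is constant.
\end{proof}

\newpage
\end{document}
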